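\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb,mathtools}
\usepackage[margin=1in]{geometry}
\usepackage{enumitem}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue,urlcolor=red]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\setlist[enumerate]{nosep,topsep=1ex}
\setlist[itemize]{nosep,topsep=1ex}

\newcommand{\eps}{\varepsilon}
\newcommand{\MM}{\operatorname{MM}}
\newcommand{\tO}{\widetilde O}
\newcommand{\hO}{\widehat O}
\newcommand{\td}{\tilde d}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}

\title{Additive Approximation of APSP:\\ Faster Algorithms and a Tight Combinatorial Bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

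\begin{document}
\maketitle

\begin{abstract}
We study All-Pairs Shortest Paths (APSP) with additive error in undirected unweighted graphs.

We solve $+2$-approximate APSP in $n^{19/9+o(1)}=O(n^{2.1112})$ time. Jin, Kirkpatrick, Stawarz and Vassilevska Williams [SODA 2026] obtained $O(n^{2.2255})$, and later results on multiple-source shortest paths and matrix multiplication imply $O(n^{2.1465})$. For pairs at distance $n^{o(1)}$ our exponent drops to $25/12$. The main new idea is that when few vertices lie on almost shortest paths, a single graph search can return exact distances for many nearby sources.

For error $+2k$ we obtain time $n^{2+2^{-\Omega(k)}}$, where earlier trade-offs gave $n^{2+\Theta(1/k)}$.

Finally, under the combinatorial clique hypothesis, we show that the $\tO(n^{7/3})$-time $+2$-approximation of Dor, Halperin and Zwick has the optimal exponent among combinatorial algorithms, and that no combinatorial algorithm achieves constant additive error in $n^{2+o(1)}$ time.
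\end{abstract}

\section{Introduction}

Given a graph on $n$ vertices, the \emph{All-Pairs Shortest Paths (APSP)} problem asks for the distance $d(u,v)$ between every two vertices. With polynomially bounded integer weights, truly subcubic time was reached only recently, by Alman and Vassilevska Williams \cite{AV26}. This paper concerns undirected unweighted graphs. There Seidel's algorithm \cite{Sei95} takes $n^{\omega+o(1)}$ time, and the matrix multiplication exponent is now known to satisfy $\omega\le 9/4$ \cite{Ope26}.

One can hope to come closer to the output size $n^2$ by allowing a small error. In \emph{$+C$-APSP} the goal is a table of estimates with $d(u,v)\le\td(u,v)\le d(u,v)+C$ for all $u,v$. Error $1$ already suffices to multiply Boolean matrices \cite{ACIM99,DHZ00}, so the central case is $C=2$. Aingworth, Chekuri, Indyk and Motwani \cite{ACIM99} solved it in $\tO(n^{5/2})$ time. Dor, Halperin and Zwick \cite{DHZ00} reduced this to $\tO(n^{7/3})$, and obtained $\tO(n^{2+1/(3k-1)})$ for $+2k$-APSP with $k\ge2$. These algorithms are \emph{combinatorial}, in the usual informal sense that they avoid fast matrix multiplication.

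All later improvements of these exponents are algebraic. Deng, Kirkpatrick, Rong, Vassilevska Williams and Zhong \cite{DKR22} reached $O(n^{2.2867})$ for $+2$-APSP, D\"urr \cite{Dur23} reached $O(n^{2.259})$, and Jin, Kirkpatrick, Stawarz and Vassilevska Williams \cite{JKSV26} reached $O(n^{2.2255})$. For $+2k$-APSP, the algorithms of Saha and Ye \cite{SY24} and of \cite{JKSV26} still have exponents of the form $2+\Theta(1/k)$.

The exponent of \cite{JKSV26} would be $2.2$ even if $\omega=2$, but a better one follows from subsequent work. Saha, Xu and Ye \cite{SXY26} compute exact distances from $s$ sources in essentially the time $\MM(s,n,n)$ of an $s\times n\times n$ matrix product. Inserted into the hitting set scheme of \cite{ACIM99,DHZ00} with degree threshold $D$, this solves $+2$-APSP in time about $n^2D+\MM(n/D,n,n)$. With Uzna\'nski's rectangular matrix multiplication bounds \cite{Uzn26}, the result is $O(n^{2.1465})$. This is the best bound we can extract from the literature, and we use it as the baseline.

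\subsection{New Results}

We write $\hO(\cdot)$ to hide $n^{o(1)}$ factors. All our algorithms are randomized and succeed with high probability.

\begin{theorem}\label{thm:main}
There is an $\hO(n^{19/9})=O(n^{2.1112})$-time algorithm for $+2$-APSP on undirected unweighted graphs with $n$ vertices.
\end{theorem}

Only distant pairs need this much time.

\begin{theorem}\label{thm:near}
For $0<\eps\le1$, integer estimates with $d(u,v)\le\td(u,v)\le(1+\eps)d(u,v)+2$ for all $u,v$ can be computed in $\hO(n^{25/12}/\eps)$ time. In particular, error $+2$ for all pairs at distance $n^{o(1)}$ takes $\hO(n^{25/12})=O(n^{2.0834})$ time.
\end{theorem}

For larger errors, the exponent converges to $2$ exponentially fast.

\begin{theorem}\label{thm:large}
For every fixed integer $k\ge2$, there is an $\hO(n^{2+x})$-time algorithm for $+4k$-APSP, where $x=\frac1{5(2^{k-1}-1)}$.
\end{theorem}

Thus $n^{2+\delta}$ time suffices for error $O(\log(1/\delta))$, in place of $O(1/\delta)$. Table~\ref{tab:results} compares these bounds with earlier ones. We have re-evaluated the earlier algorithms with the matrix multiplication bounds that we use ourselves.

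\begin{table}[h]
\centering
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{|c|c|c|c|}
\hline
Guarantee & \cite{DHZ00} (combinatorial) & Earlier work with \cite{Uzn26} & This work\\
\hline
$d+2$ & $n^{7/3}$ & $n^{2.1465}$ \cite{ACIM99,SXY26} & $n^{2.1112}$\\
$(1+\eps)d+2$ & $n^{7/3}$ & $n^{2.1057}$ \cite{DFK24,SY24} & $n^{2.0834}$\\
$d+4k$ & $n^{2+1/(6k-1)}$ & $n^{2+\Theta(1/k)}$ \cite{SY24,JKSV26} & $n^{2+O(2^{-k})}$\\
\hline
\end{tabular}
\caption{Running times for approximate APSP, for constant $\eps$ and $k$.}
\label{tab:results}
\end{table}

The ideal result would be $+2$-APSP in $n^{2+o(1)}$ time. Jin et al.\ \cite{JKSV26} ask whether this is possible, and whether it is possible for any constant error. We do not settle these questions for general algorithms. For combinatorial algorithms we answer both negatively under a standard assumption. The \emph{combinatorial $r$-Clique hypothesis} (see \cite{ABV18}) says that for no $\eps>0$ can a combinatorial algorithm detect an $r$-clique in an $N$-vertex graph in $O(N^{r-\eps})$ time.

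\begin{theorem}\label{thm:lower}
Fix an integer $k\ge1$ and $\eps>0$. Under the combinatorial $(2k+3)$-Clique hypothesis, no combinatorial algorithm solves $+(2k+1)$-APSP in $O(n^{2+1/(2^{k+1}-1)-\eps})$ time. In particular, under the combinatorial $5$-Clique hypothesis, the exponent $7/3$ of \cite{DHZ00} is optimal for combinatorial $+2$-APSP.
\end{theorem}

\subsection{Further Related Works}

Multiplicative $2$-approximation is an easier task. As Saggi and Sapir \cite{SS26} observe, the algorithms of \cite{DFK24,SY24} now solve it in $n^{2+o(1)}$ time on unweighted graphs. In $\tO(n^2)$ time, Gupta \cite{Gup25} obtains a $2$-approximation for pairs at distance $\Omega(\log\log n)$. Gupta and Shandilya \cite{GS26} use matrix multiplication to lower this threshold to a constant.

\subsection{Technical Overview}

Let $I(u,v)$ be the set of vertices that lie on a $u$--$v$ walk of length at most $d(u,v)+2$. Call the pair \emph{light} if $|I(u,v)|\le t$, and \emph{heavy} otherwise. A random set $S$ of $\tO(n/t)$ vertices meets $I(u,v)$ for every heavy pair, so $\min_{s\in S}\{d(u,s)+d(s,v)\}$ is a good estimate for these pairs. A shortest path of a light pair has all degrees at most $t$, so the sparse algorithm of \cite{DHZ00} handles light pairs in $\tO(n^2\sqrt t)$ time. This split, made according to degrees, underlies \cite{DKR22,Dur23,JKSV26}. We improve both of its sides.

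\paragraph{Light pairs.}
Lightness says more than a degree bound does. Take a set $Q$ of vertices with a common neighbor, and run one search from all of $Q$ at once. It reports $d(w,v)$ exactly whenever $w$ is the unique vertex of $Q$ nearest to $v$. Any $z\in Q$ that ties with $w$ or beats it belongs to $I(w,v)$, so a light pair has at most $t$ such rivals.

As an illustration, in a $\Delta$-regular graph without $4$-cycles, about $\Delta^2$ vertices share a neighbor with $w$. A random $Q\ni w$ of size about $\Delta^2/t$ is then likely to contain no rival. So $\tO(nt/\Delta^2)$ searches, of total cost $\tO(n^2t/\Delta)$, solve all light pairs \emph{exactly}. We use this for degrees above $t^{2/3}$, and spend the error $+2$ on the smaller degrees. Both parts cost about $n^2t^{1/3}$. In a general graph, $w$ may be hard to separate from its rivals. We show that this happens only if a small dense subgraph lies next to $w$. We remove these subgraphs, and searches cross them in batches by matrix multiplication.

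\paragraph{Heavy pairs.}
Here we need a $(\min,+)$-product whose entries may be large. Jin et al.\ \cite{JKSV26} showed that the product is easy on a cluster of small diameter, and they reach the vertices outside their clusters by scanning edges one at a time. We use their lemma only on clusters of size at least $n/t$, and cross all smaller clusters by batched searches. The cost is about $t\cdot\MM(n,n/t,n/t)$, which meets $n^2t^{1/3}$ at $t=n^{1/3}$. Batching searches over low-diameter clusters is an idea of Saha, Xu and Ye \cite{SXY26}. To make the batches large enough for our purpose, we schedule them in advance from rough distance estimates.

\paragraph{Larger errors and lower bounds.}
For Theorem~\ref{thm:large}, we use balls of radius two. A large ball contains a sampled vertex, and a small ball is cheap to cross in a batch. This lets us square the sampling rate at each level of the hierarchy of \cite{DHZ00}. For Theorem~\ref{thm:lower}, we nest $k+1$ encodings of the same clique instance inside one another. If there is no clique, each encoding forces its own detour.

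\subsection{Organization}

Section~\ref{sec:prelim} collects known tools and proves a decomposition lemma and a propagation lemma. Section~\ref{sec:two} proves Theorem~\ref{thm:near} as a warm-up and then Theorem~\ref{thm:main}. Sections~\ref{sec:large} and~\ref{sec:lower} prove Theorems~\ref{thm:large} and~\ref{thm:lower}. Section~\ref{sec:open} lists what remains open.

\section{Preliminaries}\label{sec:prelim}

Our algorithms treat components separately, so we assume that $G=(V,E)$ is connected. Distances are always measured in $G$, and the \emph{diameter} of a vertex set is the largest distance between two of its vertices. We write $N(v)$ for the neighborhood of $v$. For each ordered pair we fix a shortest path $P(u,v)$.

Each algorithm maintains a symmetric table $\td$ with zero diagonal. We initialize it with the $\tO(n^2)$-time $+O(\log n)$-approximation of \cite{DHZ00}. To \emph{update} $\td(u,v)$ with a value is to replace both $\td(u,v)$ and $\td(v,u)$ by that value if it is smaller. We only update with upper bounds on $d(u,v)$, so at all times
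\begin{equation}\label{eq:table}
d(u,v)\le\td(u,v)\le d(u,v)+O(\log n).
\end{equation}

For $1\le q\le n$, a \emph{$q$-sample} contains each vertex independently with probability $\min\{1,C\log n/q\}$, where $C$ is a large constant. With high probability it has $\tO(n/q)$ vertices and meets each of polynomially many prescribed sets of size at least $q$. In particular, for integer $q$ it contains one of the last $q$ vertices of every path $P(u,v)$ that has so many vertices. We assume that these events hold.

Let $\MM(n_1,n_2,n_3)$ be the time to multiply integer matrices of shapes $n_1\times n_2$ and $n_2\times n_3$ with $O(\log n)$-bit entries. Dimensions are rounded up, and we take the worst of their orderings. Let $\omega(a,b,c)$ be the exponent of $\MM(n^a,n^b,n^c)$. This function is symmetric, homogeneous and convex \cite{LR83}. The following bound extends \cite{Ope26}; see also \cite{ABZ26}.

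\begin{lemma}[{\cite[Theorem 1.1]{Uzn26}}]\label{lem:omega}
Let $a\ge b\ge c>0$. If $c\le\frac{ab}{a+b}$, then $\omega(a,b,c)=a+b$. Otherwise $\omega(a,b,c)\le\frac{(ab+bc+ca)^2}{4abc}$.
\end{lemma}

The lemma holds over $\mathbb Q$, and so applies to integer matrices. We need only these values:
\begin{equation}\label{eq:values}
\begin{aligned}
\omega(6,2,3)&=9, &\quad \omega(5,3,3)&\le9, &\quad \omega(7,9,9)&\le19, &\quad \omega(9,12,12)&\le25,\\
\omega(9,6,6)&\le16, & \omega(5,6,6)&\le13, & \omega(1,2,2)&=4, & \omega(2,5,10)&=15.
\end{aligned}
\end{equation}
The hidden $n^{o(1)}$ factors are uniform over all shapes we use, since the exponents of the dimensions can be rounded up to an arbitrarily fine finite grid.

\begin{lemma}[\cite{SXY26}]\label{lem:mssp}
For $S\subseteq V$, a randomized algorithm computes $d(s,v)$ for all $(s,v)\in S\times V$ in $\hO(\MM(|S|,n,n))$ time.
\end{lemma}

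The \emph{$(\min,+)$-product} of $A$ and $B$ has entries $\min_k\{A[i,k]+B[k,j]\}$. A minimizing $k$ is a \emph{witness}. We write $d[X,Y]$ for the matrix of distances between $X$ and $Y$.

\begin{lemma}\label{lem:minplus}
Let $A$ and $B$ have shapes $n_1\times n_2$ and $n_2\times n_3$, let $\mu=\MM(n_1,n_2,n_3)$, and let $M\ge1$.
\begin{enumerate}[label=(\roman*)]
\item If all entries are in $\{0,\dots,M,\infty\}$, then the $(\min,+)$-product and witnesses for its finite entries can be found in $\tO(M\mu)$ time (see \cite{Zwi02}).
\item If all entries are in $\{0,\dots,n\}$, and any two entries in the same row of $B$ differ by at most $M$, then the product can be found in $\tO(M\mu)$ time \cite{JKSV26}.
\item If all entries are in $\{0,\dots,n\}$, then the product can be approximated from above within a factor $1+\eps$ in $\tO(\mu/\eps)$ time \cite{Zwi02}.
\end{enumerate}
\end{lemma}

\subsection{A Decomposition Lemma}

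We represent edge sets in a form that suits batched searches.

\begin{definition}
A \emph{block} is a pair $(A,B)$ of nonempty vertex sets such that $A\cup B$ has diameter $O(\log n)$. It \emph{covers} the edges of $G$ with one endpoint in $A$ and the other in $B$. A \emph{cover} of $F\subseteq E$ consists of a set $E_0\subseteq E$ of \emph{loose edges} and a family $\cB$ of blocks, such that every edge of $F$ is loose or is covered by a block.
\end{definition}

The next lemma says that each vertex either has its edges covered cheaply, or can be isolated from any small set of rivals.

\begin{lemma}\label{lem:decomp}
Let $K\le c\le t\le n$ be powers of two, and let $H$ be a subgraph of $G$ with maximum degree at most $t$. In $\tO(nt^2)$ time we can compute the following, the first two deterministically.
\begin{enumerate}[label=(\roman*)]
\item A set $W\subseteq V$, which is empty if $c=t$.
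\item A cover of the edges of $H$ that have an endpoint outside $W$. It has at most $nc$ loose edges and $\tO(n/K)$ blocks $(A,B)$, each with $|A|\le t$ and $|B|\le c$.
\item A random family $\cQ$ of $\tO(nK/c)$ vertex sets, each of diameter at most $2$, with total size $\tO(n)$. For any fixed $w\in W$ and $X\subseteq V$ with $|X|\le t$, with high probability some $Q\in\cQ$ satisfies $w\in Q$ and $Q\cap X\subseteq\{w\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Replace each edge of $H$ by two opposite arcs. We will delete arcs, and $\Gamma(w)$ always denotes the current set of out-neighbors of $w$. There is one phase for each $\Delta=t/2,t/4,\dots,c$, and none if $c=t$. At the start of phase $\Delta$, all out-degrees are at most $2\Delta$. Put $r=\Delta K/c$. The phase has three steps.

\emph{Extracting blocks.} Visit each vertex $w$ once, skipping it if $|\Gamma(w)|\le\Delta$. Among the vertices with an arc into $\Gamma(w)$, let $A$ consist of the $t$ with the most such arcs, or of all of them if there are fewer than $t$. No vertex has more such arcs than $w$, so we may break ties to get $w\in A$. If at most $r\Delta/2$ arcs go from $A$ to $\Gamma(w)$, do nothing. Otherwise split $\Gamma(w)$ into at most $2\Delta/c$ sets $B$ of size at most $c$, output the blocks $(A,B)$, and delete all arcs from $A$ to $\Gamma(w)$. This deletes every arc leaving $w$.

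The vertices of these blocks are within distance $2$ of $w$, so each block has diameter at most $4$. The phase starts with at most $2n\Delta$ arcs, so it performs at most $4n/r$ extractions. They produce at most $(4n/r)(2\Delta/c)=8n/K$ blocks. A visit takes $\tO(t^2)$ time, by scanning the arcs that enter $\Gamma(w)$.

\emph{Sampling sets.} Repeat the following experiment $\Theta(\log n)$ times independently. Select each vertex $y$ with probability $1/\Delta$. For each selected $y$, color its current in-neighbors independently and uniformly with $2r$ colors, and add the nonempty color classes to $\cQ$. Each class has the common neighbor $y$, and hence diameter at most $2$. In expectation, an experiment produces at most $2rn/\Delta=2nK/c$ sets, of total size at most $2n$. We discard its output if it exceeds either bound by a factor of more than $100$. This has probability at most $1/50$.

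Consider a vertex $w$ that still has $|\Gamma(w)|>\Delta$, and a set $X$ of size at most $t$. The visit to $w$ was not skipped and caused no extraction. By the choice of $A$, at most $r\Delta/2$ arcs went from $X$ to $\Gamma(w)$ at that time, and later deletions preserve this. Hence more than $\Delta/2$ vertices $y\in\Gamma(w)$ have at most $r$ in-neighbors in $X$. An experiment selects one of them with probability at least $1-e^{-1/2}>1/3$. For such a selected $y$, with probability at least $1/2$ no vertex of $X\setminus\{w\}$ receives the color of $w$. So each experiment contributes a set as in (iii) with probability at least $1/6-1/50$, and with high probability some experiment does.

\emph{Closing the phase.} Add every $w$ with $|\Gamma(w)|>\Delta$ to $W$, and delete the arcs leaving it. All out-degrees are now at most $\Delta$, as the next phase requires.

At the end at most $nc$ arcs remain, and we make their edges loose. If $w\notin W$, each arc leaving $w$ either remains or was deleted in an extraction, so its edge is loose or covered by a block. Summing over the $O(\log n)$ phases gives the stated bounds.
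\end{proof}

\subsection{A Propagation Lemma}

We next run many searches through a cover at once. Each search starts from a set of nearby vertices and extends their current estimates by up to $L$ edges.

\begin{lemma}\label{lem:prop}
Let $\cQ$ be a family of $b$ nonempty vertex sets, each of diameter at most $2$, with total size $\tO(n)$. Let $(E_0,\cB)$ be a cover of $F\subseteq E$, let $1\le L\le n$ be an integer, and let $\td_0$ denote the current table. In time
\[
\tO\Big(n^2+b|E_0|+L\sum_{(A,B)\in\cB}\MM(b/L,|A|,|B|)\Big)
\]
we can update the table so that the following holds. If $w\in Q\in\cQ$, and there is a path from $x$ to $v$ that consists of $\ell\le L$ edges of $F$, then
\[
\min_{z\in Q}\td(z,v)\le\td_0(w,x)+\ell.
\]
\end{lemma}

\begin{proof}
For each $Q\in\cQ$ and $y\in V$ we keep a value $f_Q(y)$ and an \emph{owner} $z_Q(y)\in Q$, with the invariant $d(z_Q(y),y)\le f_Q(y)$. Initially $f_Q(y)=\min_{z\in Q}\td_0(z,y)$, and the owner is a minimizer. At the end we update $\td(z_Q(y),y)$ with $f_Q(y)$. These two steps take $\tO(n^2)$ time.

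Regard each loose edge as a block with one vertex on each side. To \emph{relax} a block for $Q$, consider each edge $yy'$ that it covers, in both directions. If $f_Q(y)+1<f_Q(y')$, set $f_Q(y')$ to $f_Q(y)+1$ and copy the owner of $y$ to $y'$. Here the value and owner of $y$ are those held just before the relaxation. This preserves the invariant.

\emph{The schedule.} By the invariant and \eqref{eq:table}, at all times $|f_Q(y)-d(w,y)|=O(\log n)$ for all $w\in Q$ and $y\in V$. For a block $\beta$, let $\theta$ be the initial value of $f_Q$ at some fixed vertex of $\beta$. Define the window $J(Q,\beta)=[\theta-h,\theta+h]$, where $h$ is a sufficiently large constant multiple of $\lceil\log n\rceil$. Since $\beta$ has diameter $O(\log n)$, all values of $f_Q$ on $\beta$ stay in this window. We run rounds $i=0,\dots,2L-1$. In round $i$, we relax $\beta$ for $Q$ exactly when $i$ is congruent modulo $L$ to an integer in $J(Q,\beta)$.

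\emph{Correctness.} Let the path be $x=x_0,\dots,x_\ell=v$, and put $a=\td_0(w,x)$. It suffices to show that $f_Q(v)\le a+\ell$ at the end. If $a+\ell\ge\td_0(w,v)$, this holds from the start. Otherwise, for every $j$,
\[
d(w,x_j)\le a+j<\td_0(w,v)-(\ell-j)\le d(w,x_j)+O(\log n),
\]
by \eqref{eq:table} and the triangle inequality. So for large enough $h$, we have $a+j\in J(Q,\beta)$ for every block $\beta$ containing $x_j$. Thus for $j<\ell$, a block covering $x_jx_{j+1}$ is relaxed for $Q$ in round $(a\bmod L)+j\le2L-2$. Initially $f_Q(x_0)\le a$, and by induction $f_Q(x_{j+1})\le a+j+1$ after that round.

\emph{Running time.} Each pair $(Q,\beta)$ is scheduled in $O(\log n)$ rounds. So building the schedule and relaxing the loose edges take $\tO(L+b|E_0|+b|\cB|)$ time, which is within the bound. Now fix $(A,B)\in\cB$. It receives $\tO(b)$ requests over $2L$ rounds. Split the requests of each round into batches of size $\lceil b/L\rceil$, with at most one smaller batch. This gives $\tO(L)$ batches in all. A batch amounts to two $(\min,+)$-products, one for each direction. The first factor has a row of values $f_Q$ for each request. The second is the adjacency matrix between $A$ and $B$, with entries $1$ and $\infty$. After we subtract from each row the left end of its window, all finite entries lie in $\{0,\dots,2h\}$. By Lemma~\ref{lem:minplus}(i), the batch takes $\tO(\MM(b/L,|A|,|B|))$ time, and the witnesses tell us which owners to copy.
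\end{proof}

\section{Faster \texorpdfstring{$+2$}{+2}-Approximate APSP}\label{sec:two}

For $u,v\in V$ and $S\subseteq V$, define
\[
I(u,v)=\{z\in V: d(u,z)+d(z,v)\le d(u,v)+2\},\qquad
d_S(u,v)=\min_{s\in S}\{d(u,s)+d(s,v)\}.
\]
If $S$ meets $I(u,v)$, then $d_S(u,v)\le d(u,v)+2$. The triangle inequality gives three further facts.
\begin{enumerate}[label=(I\arabic*)]
\item If $x$ lies on a shortest $u$--$v$ path, then $N(x)\subseteq I(u,v)$.
\item If $x$ lies on a shortest $u$--$v$ path, then $I(u,x)\cup I(x,v)\subseteq I(u,v)$.
\item If $d(u,z)\le2$ and $d(z,v)\le d(u,v)$, then $z\in I(u,v)$.
\end{enumerate}

\subsection{Light Pairs and a Warm-Up Algorithm}

The following lemma is the main step of both Theorem~\ref{thm:main} and Theorem~\ref{thm:near}.

\begin{lemma}\label{lem:light}
Let $K\ge2$ be a power of two with $K=O(n^{1/9})$. In $\hO(n^2K)$ time we can ensure, with high probability, that $\td(u,v)\le d(u,v)+2$ for all pairs with $|I(u,v)|\le K^3$.
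\end{lemma}

Before proving it, we derive the warm-up result.

\begin{proof}[Proof of Theorem~\ref{thm:near}]
Apply Lemma~\ref{lem:light} with $K=\Theta(n^{1/12})$, in $\hO(K^{25})$ time. Let $S$ be a $K^3$-sample, so $|S|=\tO(K^9)$. Compute $d[S,V]$ by Lemma~\ref{lem:mssp}. Then approximate $d_S$ within a factor $1+\eps/3$ by Lemma~\ref{lem:minplus}(iii), round down, and update the table. Since $\omega(9,12,12)\le25$, this takes $\hO(K^{25}/\eps)$ time. If $u\ne v$ and $|I(u,v)|>K^3$, then $S$ meets $I(u,v)$, and
\[
\td(u,v)\le(1+\eps/3)(d(u,v)+2)\le(1+\eps)d(u,v)+2.
\]
As the estimates are integers, the error is at most $2$ whenever $d(u,v)<1/\eps$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:light}]
Put $t=K^3$, and call $(u,v)$ light if $|I(u,v)|\le t$. Let $H$ be the subgraph induced by the vertices of degree at most $t$ in $G$. By (I1), every shortest path of a light pair lies in $H$. For each power of two $c\in[K^2,t]$, apply Lemma~\ref{lem:decomp} to $H$. This gives a set $W_c$, a cover $\cC_c$ and a family $\cQ_c$, in total time $\tO(nK^6)\le\tO(n^2)$.

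Put $L=\lceil n/K^7\rceil$, and let $T$ be an $L$-sample, so $|T|=\tO(K^7)$. Enter the exact distances from $T$ into the table by Lemma~\ref{lem:mssp}. A $K^7\times n\times n$ product splits into $O(n^2/K^{18})$ products of shape $K^7\times K^9\times K^9$. Since $\omega(7,9,9)\le19$, this step takes $\hO(n^2K)$ time. All calls to Lemma~\ref{lem:prop} below use this value of $L$.

Say that level $c$ is \emph{finished} if $\td(w,v)=d(w,v)$ for every light pair $(w,v)$ with $w\in W_c$. Level $t$ is finished because $W_t$ is empty.

\begin{claim}\label{clm:level}
Suppose that level $c$ is finished, and that we apply Lemma~\ref{lem:prop} to some family $\cQ$ and the cover $\cC_c$. Afterwards, for every light pair $(w,v)$ and every $Q\in\cQ$ containing $w$, some $z\in Q$ has $\td(z,v)\le d(w,v)$.
\end{claim}

\begin{proof}
Let $x$ be the last vertex of $P(w,v)$ in $\{w\}\cup T\cup W_c$. The entry $\td(w,x)$ was exact before the call. This is clear if $x=w$ or $x\in T$. If $x\in W_c$, it holds because $(x,w)$ is light by (I2). By the choice of $T$, at most $L$ edges follow $x$. Each of them lies in $H$ and has an endpoint outside $W_c$, so it belongs to the edge set covered by $\cC_c$. Lemma~\ref{lem:prop} now gives $z\in Q$ with $\td(z,v)\le d(w,x)+d(x,v)=d(w,v)$.
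\end{proof}

\emph{Step 1: exact distances.} For $c=t/2,t/4,\dots,K^2$, apply Lemma~\ref{lem:prop} to $\cQ_c$ and $\cC_{2c}$. We show by induction that this finishes level $c$. Let $(w,v)$ be light with $w\in W_c$. By Lemma~\ref{lem:decomp}(iii), with high probability some $Q\in\cQ_c$ has $Q\cap I(w,v)=\{w\}$, and we take a union bound over all pairs and levels. Level $2c$ is finished, so Claim~\ref{clm:level} gives $z\in Q$ with
\[
d(z,v)\le\td(z,v)\le d(w,v).
\]
Also $d(w,z)\le2$, so $z\in I(w,v)$ by (I3). Hence $z=w$, and $\td(w,v)=d(w,v)$.

\emph{Step 2: sources of degree at least $K$.} Take a $K$-sample, and assign each vertex of degree at least $K$ in $G$ to one sampled neighbor. The vertices assigned to the same neighbor form a set $Q$. This gives $\tO(n/K)$ disjoint sets of diameter at most $2$. Apply Lemma~\ref{lem:prop} to them with the cover $\cC_{K^2}$. Then for each such $Q$, each $w\in Q$ and each $v$, update $\td(w,v)$ with $2+\min_{z\in Q}\td(z,v)$, which is an upper bound on $d(w,v)$. These updates take $O(n^2)$ time. By Claim~\ref{clm:level}, we now have $\td(w,v)\le d(w,v)+2$ for every light pair in which $w$ has degree at least $K$.

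\emph{Step 3: all sources.} From each $v$, run Dijkstra's algorithm on the edges that have an endpoint of degree less than $K$, together with an edge $vw$ of weight $\td(v,w)$ for every $w$. Update the table with the results. This takes $\tO(n^2K)$ time. Let $(u,v)$ be light. If all vertices of $P(u,v)$ have degree less than $K$, the search finds $d(u,v)$. Otherwise let $w$ be the first vertex of $P(u,v)$ with degree at least $K$. The pair $(w,v)$ is light by (I2), and the search includes the part of the path between $w$ and $u$. So it finds a value at most $d(v,w)+2+d(w,u)=d(u,v)+2$.

\emph{Running time.} It remains to bound the $O(\log n)$ calls to Lemma~\ref{lem:prop}. For each call there is a $c\in[K^2,K^3]$ such that it has $b=\tO(nK/c)$ sets, $O(nc)$ loose edges, and $\tO(n/K)$ blocks with sides of size at most $K^3$ and $2c$. (In Step 2, $c=K^2$.) The loose edges cost $\tO(n^2K)$. Since $b/L=\tO(K^8/c)$, the blocks cost
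\[
\tO\Big(\frac n{K^7}\cdot\frac nK\cdot\MM(K^8/c,\,c,\,K^3)\Big).
\]
In base $K$, the exponents of this shape are a convex combination of $(6,2,3)$ and $(5,3,3)$. By \eqref{eq:values} and convexity, the product takes $\hO(K^9)$ time. So the blocks cost $\hO(n^2K)$ as well.
\end{proof}

\subsection{An Algorithm for All Distances}

To remove the factor $1+\eps$, we must match $d_S$ with no loss.

\begin{lemma}\label{lem:hub}
Let $S\subseteq V$ be a nonempty set of size $\tO(n^{2/3})$. In $\hO(n^{19/9})$ time we can ensure, with high probability, that $\td(u,v)\le d_S(u,v)$ for all $u,v$.
\end{lemma}

\begin{proof}
Let $K=\Theta(n^{1/9})$ be a power of two, so $|S|=\tO(K^6)$. Put $m=2\log_2K$. For $0\le i\le m$, let $T_i$ be a $2^i$-sample. Then $T_0=V$ and $|T_m|=\tO(K^7)$. Enter the exact distances from $S\cup T_m$ into the table. By Lemma~\ref{lem:mssp} and $\omega(7,9,9)\le19$, this takes $\hO(K^{19})$ time.

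\emph{Clusters.} We use standard ball growing \cite{Awe85} on a copy of $G$. Pick a remaining vertex, and let $B_j$ be the ball of radius $j$ around it in the remaining graph. Take the least $j$ with $|B_{j+1}|\le2|B_j|$, and note that $j\le\log_2n$. Output $B_{j+1}$ as a \emph{cluster}, delete $B_j$, and repeat until no vertex remains. This takes $O(n^2)$ time. The clusters have diameter $O(\log n)$ and total size at most $2n$. Every edge lies inside a cluster, namely the one output when an endpoint of the edge is first deleted. Call a cluster \emph{large} if it has at least $K^6$ vertices, and \emph{small} otherwise.

\emph{Large clusters.} Split the large clusters into sets of size at most $K^6$, using $O(n/K^6)=O(K^3)$ sets in all. For each such set $C$, compute the $(\min,+)$-product of $d[V,S]$ and $d[S,C]$, and update the table. Two entries in the same row of $d[S,C]$ differ by $O(\log n)$. By Lemma~\ref{lem:minplus}(ii) and $\omega(9,6,6)\le16$, the total time is $\hO(K^3\cdot K^{16})$. Let $Y$ be the union of the large clusters. We now have $\td\le d_S$ on $V\times(S\cup Y)$.

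\emph{Small clusters.} The blocks $(C,C)$, over all small clusters $C$, cover every edge with an endpoint outside $Y$. For $i=m-1,\dots,0$, apply Lemma~\ref{lem:prop} to this cover, with the singletons $\{u\}$ for $u\in T_i$ and with $L=2^{i+1}$.

We claim that $\td\le d_S$ on $T_i\times V$ after call $i$. For $i=m$ this holds before any call. Let $i<m$, $u\in T_i$ and $v\in V$, and let $s\in S$ attain $d_S(u,v)$. Let $x$ be the last vertex of $P(s,v)$ in $S\cup Y\cup T_{i+1}$. Before the call we had
\[
\td(u,x)\le d_S(u,x)\le d(u,s)+d(s,x).
\]
For $x\in T_{i+1}$ this uses the induction hypothesis and the symmetry of $\td$ and $d_S$. At most $2^{i+1}$ edges follow $x$ on $P(s,v)$, and each has an endpoint outside $Y$. So the call gives $\td(u,v)\le d(u,s)+d(s,x)+d(x,v)=d_S(u,v)$. The case $i=0$ is the conclusion of the lemma.

Finally we bound the cost of a call. It has $b=\tO(K^9/L)$ sets and no loose edges. Write $L=K^\lambda$, and $|C|=K^\gamma$ for a small cluster $C$, so that $(\lambda,\gamma)\in[0,2]\times[0,6]$. The cluster contributes
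\[
\tO\big(L\cdot\MM(K^9/L^2,|C|,|C|)\big)=\hO\big(|C|\cdot K^{\varphi(\lambda,\gamma)}\big),
\quad\text{where }\varphi(\lambda,\gamma)=\lambda+\omega(9-2\lambda,\gamma,\gamma)-\gamma.
\]
The function $\varphi$ is convex. At the corners, $\varphi(0,0)=9$ and $\varphi(2,0)=7$, while \eqref{eq:values} gives $\varphi(0,6)\le10$ and $\varphi(2,6)\le9$. Hence $\varphi\le10$ on the whole rectangle. Summing over the clusters, each of the $O(\log n)$ calls takes $\hO(nK^{10})=\hO(K^{19})$ time.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $K=\Theta(n^{1/9})$ be a power of two. Lemma~\ref{lem:light} handles the pairs with $|I(u,v)|\le K^3$ in $\hO(n^{19/9})$ time. Let $S$ be a $K^3$-sample, so $|S|=\tO(n^{2/3})$. For every other pair, $S$ meets $I(u,v)$, and therefore $d_S(u,v)\le d(u,v)+2$. Lemma~\ref{lem:hub} handles these pairs in the same time.
\end{proof}

\section{Faster \texorpdfstring{$+4k$}{+4k}-Approximate APSP}\label{sec:large}

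As in \cite{DHZ00}, we pass from sparse sets of sources to denser ones, and lose a constant at each step. The following lemma performs one step.

\begin{lemma}\label{lem:step}
Let $1\le c\le\sqrt n$ be an integer, let $S$ be a $c^2$-sample, and let $U\subseteq V$. Suppose that $\td\le d+e$ on $S\times V$, where $e\ge0$. With high probability, we can ensure that $\td\le d+e+4$ on $U\times V$ in time
\[
\tO\big(n^2+|U|nc+nc\cdot\MM(|U|/c^2,\,c,\,c^2)\big).
\]
\end{lemma}

\begin{proof}
Call a vertex $x$ \emph{near} if some $p(x)\in S$ is within distance $2$ of it, and \emph{far} otherwise. One breadth-first search from $S$ finds the near vertices and the map $p$. The ball of radius $2$ around a far vertex misses $S$, so it has fewer than $c^2$ vertices.

We build a cover of the edges with a far endpoint. Initially all vertices are unmarked. Visit each far vertex $w$. While it has at least $c$ unmarked neighbors, choose a set $A$ of $c$ of them, mark these, and output the block $(A,\bigcup_{a\in A}N(a))$. This block covers all edges incident to $A$, and it lies within distance $2$ of $w$. So we obtain at most $n/c$ blocks, with sides of size at most $c$ and $c^2$. At the end, make the edges from far vertices to unmarked vertices loose. There are at most $nc$ of them. The construction takes $O(n^2)$ time.

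For each $u\in U$ and each near $x$, update $\td(u,x)$ with $\td(u,p(x))+2$. This value lies between $d(u,x)$ and $d(u,x)+e+4$. Then apply Lemma~\ref{lem:prop} to the singletons of $U$ and our cover, with $L=c^2$. The running time is as stated.

For $u\in U$ and $v\in V$, let $x$ be the last near vertex of $P(u,v)$, or $x=u$ if there is none. The vertices after $x$ are far, and in particular lie outside $S$. So at most $c^2$ edges follow $x$, and each has a far endpoint. Thus $\td(u,v)\le d(u,x)+e+4+d(x,v)=d(u,v)+e+4$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:large}]
Put $K=n^x$ and $c_i=K^{2^i-1}$ for $0\le i\le k-1$. Then $c_0=1$, $c_i=Kc_{i-1}^2$ and $c_{k-1}=n^{1/5}$. Also put $c_k=n^{1/4}$. Rounding these numbers to integers affects only constant factors. Let $S_i$ be a $c_i^2$-sample, so that $S_0=V$.

Since $|S_k|=\tO(\sqrt n)$ and $\omega(1,2,2)=4$, Lemma~\ref{lem:mssp} gives exact distances from $S_k$ in $\hO(n^2)$ time. For $i=k,\dots,1$, apply Lemma~\ref{lem:step} with $c=c_i$, $S=S_i$ and $U=S_{i-1}$. The final error is at most $4k$.

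For $i=k$ we have $|U|=\tO(n^{3/5})$. As $\omega(2,5,10)=15$, the time is
\[
\tO\big(n^2+n^{5/4}\MM(n^{1/10},n^{1/4},n^{1/2})\big)=\hO(n^2).
\]
For $i<k$ we have $|U|=\tO(nK/c)$, so $|U|nc=\tO(n^2K)$. Moreover $c^5=O(n)$, so the product in Lemma~\ref{lem:step} splits into $\tO(nK/c^5)$ products of shape $c^2\times c\times c^2$. Each takes $\hO(c^4)$ time. The last term of the running time is therefore $\hO(nc\cdot nK/c)=\hO(n^2K)$.
\end{proof}

\section{A Lower Bound for Combinatorial Algorithms}\label{sec:lower}

Reductions from clique detection through layers of vertex tuples appear in \cite{LVW18}, and for approximate distances in \cite{DJVW22}. In our construction every path tests the clique instance several times, and the penalties for failing add up.

Fix $m\ge2$ and put $M=N^{2^m-1}$. An \emph{unbalanced instance} is a $(2m+1)$-partite graph with parts $Z,A_1,B_1,\dots,A_m,B_m$, where $|Z|=N$ and $|A_j|=|B_j|=N^{2^{j-1}}$. The product of the part sizes is $M^2N$.

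\begin{lemma}\label{lem:reduction}
Detecting a $(2m+1)$-clique in an unbalanced instance reduces, in $O(M^2)$ time, to one instance of $+(2m-1)$-APSP on $O(M)$ vertices.
\end{lemma}

\begin{proof}
Let $Y_0$ contain only the empty tuple. For $1\le j\le m$, let
\[
Y_j=Z\times(A_1\times B_1)\times\dots\times(A_{j-1}\times B_{j-1}).
\]
For $0\le j\le m$ we have $|Y_j|=N^{2^j-1}$, and we define the layers
\[
L_j=Y_j\times A_{j+1}\times\dots\times A_m,\qquad
R_j=Y_j\times B_{j+1}\times\dots\times B_m.
\]
Every layer has $M$ elements, and $L_m=R_m=Y_m$.

For $1\le j\le m$, \emph{left gadget $j$} is a bipartite graph between fresh copies of $L_{j-1}$ and $L_j$. It joins $(y,a_j,\dots,a_m)$ to $(y',a_{j+1},\dots,a_m)$ when $y$ is a prefix of $y'$ and the entries of $y'$ form a clique together with $a_j,\dots,a_m$. \emph{Right gadget $j$} is defined in the same way on $R_{j-1}$ and $R_j$. Arrange the gadgets in the order left $1,\dots,m$, then right $m,\dots,1$. Two consecutive gadgets face each other with copies of the same layer. Connect them by a \emph{bundle} of $M$ disjoint paths of length $m$, each joining the two copies of one element. The resulting graph has $O(M)$ vertices and can be built in $O(M^2)$ time.

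Call a pair of vertices $u=(a_1,\dots,a_m)\in L_0$ and $v=(b_1,\dots,b_m)\in R_0$ \emph{valid} if these $2m$ entries form a clique. Put $\ell=2m+(2m-1)m$. This is the length of a path that uses one edge of each gadget and one path of each bundle.

Suppose that $z,a_1,b_1,\dots,a_m,b_m$ form a clique. Then the pair $(u,v)$ above is valid, and following the prefixes of $(z,a_1,b_1,\dots,a_{m-1},b_{m-1})$ gives a $u$--$v$ path of length $\ell$.

Now suppose that there is no $(2m+1)$-clique, and consider a simple path between a valid pair $u,v$. Each gadget and each bundle separates $u$ from $v$. So the path uses an odd number of edges of each gadget, and an odd number of paths of each bundle. If it uses at least three paths of some bundle, its length is at least $\ell+2m$. Otherwise it visits the gadgets in order, once each. Let $y\in Y_m$ be the element at which it crosses the middle bundle, and let $y_j$ be the prefix of $y$ in $Y_j$. The edges of left gadget $j$ preserve both the prefix in $Y_{j-1}$ and the coordinates in $A_{j+1},\dots,A_m$. Hence the path enters this gadget at $(y_{j-1},a_j,\dots,a_m)$ and leaves it at $(y_j,a_{j+1},\dots,a_m)$. The symmetric statement holds on the right.

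Suppose that for some $j$ the path used a single edge in both left gadget $j$ and right gadget $j$. Then the entries of $y_j$ would form a clique with $a_j,\dots,a_m$, and also with $b_j,\dots,b_m$. As $(u,v)$ is valid, all these vertices together would form a clique with one vertex in each part, a contradiction. So for every $j$ the path uses at least three edges in one of these two gadgets, and its length is again at least $\ell+2m$.

A $(2m+1)$-clique therefore exists if and only if some valid pair receives an estimate smaller than $\ell+2m$. We check this in $O(M^2)$ time.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Put $m=k+1$. We may assume that the clique instance is $(2m+1)$-partite and, after padding, that all its parts have size $N_0=N^{2^{m-1}}$ for an integer $N$. Splitting the parts yields $N_0^{2m+1}/(M^2N)$ unbalanced instances, and every $(2m+1)$-clique lies in one of them. By Lemma~\ref{lem:reduction}, an algorithm as in the theorem solves each of them in time
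\[
O\big(M^2+M^{2+1/(2^m-1)-\eps}\big)=O(M^2+M^{2-\eps}N).
\]
If the algorithm is randomized, we repeat it $O(\log N)$ times and take the majority answer. The total time is $\tO(N_0^{2m+1}(N^{-1}+M^{-\eps}))$, which is $O(N_0^{2m+1-\delta})$ for some $\delta>0$. The reduction is combinatorial, so this contradicts the hypothesis.
\end{proof}

\section{Open Problems}\label{sec:open}

Whether $+2$-APSP, or $+C$-APSP for some constant $C$, admits an $n^{2+o(1)}$-time algorithm remains open. By Theorem~\ref{thm:lower}, such an algorithm cannot be combinatorial unless the combinatorial clique hypothesis fails. Our reduction gives no superquadratic bound for algebraic algorithms.

A more modest goal is to close the gap between Theorems~\ref{thm:main} and~\ref{thm:near}. An $\hO(\MM(n,|S|,n))$-time version of Lemma~\ref{lem:hub} for arbitrary $S$ would give the exponent $25/12$ at all distances.

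Finally, for $k\ge2$ the best exponent of a combinatorial algorithm for $+2k$-APSP lies, conditionally, between $2+1/(2^{k+1}-1)$ and $2+1/(3k-1)$. Can the exponential convergence of Theorem~\ref{thm:large} be achieved without matrix multiplication?

\end{document}
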